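\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\mmse}{mmse}

\title{Monotone functions: optimal sample complexity\\ and local sorting in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $2^{O(\sqrt n/\eps)}$ uniform examples suffice to learn monotone Boolean functions on $\zo^n$ to error $\eps$, properly and agnostically. This matches the known lower bound, and removes the factor $\log n$ that has been in the exponent since the work of Bshouty and Tamon (JACM '96). The learner is not time-efficient. It is based on a covering theorem: Boolean functions of total influence $k$ can be described to within distance $\eps$ by $2^{O(k/\eps)}\log n$ bits.

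We also give a local computation algorithm that sorts binary labels on a poset with $\Delta^{O(1)}\log(N/\delta)$ queries and $\poly(\Delta,\log(N/\delta))$ time. Here $N$ is the size of the poset, $\Delta$ bounds the numbers of predecessors and successors, and $\delta$ is the failure probability. The previous bound, due to Lange, Rubinfeld and Vasilyan (FOCS '22), was $(\Delta\log(N/\delta))^{O(\log h)}$ for posets of height $h$.
\end{abstract}

\section{Introduction}

\textbf{Proper learning of monotone functions.} We study the following problem.
\begin{center}
\emph{How many uniformly random labeled examples are needed to find a monotone function on $\zo^n$ whose error is within $\eps$ of that of the best monotone function?}
\end{center}
When the labels come from a monotone function, Bshouty and Tamon \cite{BT96} showed that $2^{O((\sqrt n/\eps)\log(\eps\sqrt n))}$ examples suffice for $\eps\ge2/\sqrt n$. Lange, Rubinfeld and Vasilyan \cite{LRV22} gave a proper learner with sample complexity and run-time $n^{O(\sqrt n/\eps)}$. Lange and Vasilyan \cite{LV23} then handled arbitrary labels in time $2^{\tilde O(\sqrt n/\eps)}$. The lower bound is $2^{\Omega(\sqrt n/\eps)}$ \cite{BCO15,Bla24}. So for constant $\eps$, the sample complexity was known only to lie between $2^{\Omega(\sqrt n)}$ and $2^{O(\sqrt n\log n)}$. We prove that the lower bound is the right answer, for the whole range of $\eps$ (Theorem~\ref{thm:learn}).

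\textbf{Monotonicity testing.} The same gap was open for testing monotonicity from random examples, where the lower bound is due to Black \cite{Bla24}. We close it, and we do so for the harder task of estimating the distance to monotonicity (Corollary~\ref{cor:test}).

\textbf{Poset sorting.} The learners of \cite{LRV22,LV23} rest on the main theorem of \cite{LRV22}, which is a local computation algorithm (LCA) for the following task.
\begin{center}
\emph{Given query access to binary labels on a poset, provide query access to a monotone labeling that is reached by repeatedly exchanging two labels that are out of order.}
\end{center}
Its cost is $(\Delta\log(N/\delta))^{O(\log h)}$, and the height $h$ can be as large as $\Delta$. We reduce the cost to a fixed polynomial, for all posets (Theorem~\ref{thm:lca}).

\textbf{What is not proved.} Our learner uses exhaustive search. It improves the sample bounds of \cite{LRV22,LV23}, but not their run-time, and we do not know how to obtain both at once. The exponent of $\Delta$ in our LCA is a very large constant. On the truncated hypercube, the LCA does not improve the specialized bound in \cite{LRV22}.

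\subsection{Our LCA for sorting}

The algorithm of \cite{LRV22} composes $O(\log h)$ maximal matching LCAs, and their costs multiply. We use one random process instead. Its analysis follows the labels as they move. The graph of out-of-order pairs of labels only loses edges. Moreover, however we weight the edges at a label, a swap chosen according to these weights destroys at least half of their total in expectation. This substitutes for the deletion of matched vertices in a matching algorithm.

We use this property inside the framework that Ghaffari \cite{Gha16,Gha22} developed for maximal independent set. From his work we take adaptive marking probabilities, randomness fixed in advance, and candidate lists that shrink as a round approaches. Since a swap does not delete its endpoints, we need a different progress argument, which we give by a potential function. The final phase is the shattering technique of \cite{Bec91,BEPS16}.

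\subsection{Our approach to sample complexity}

Monotone functions have total influence at most $\sqrt n$, so it is enough to find short descriptions of functions of influence $k$. Split the coordinates into two halves and view the function as a matrix. If rows can be described by $2^t$ bits and columns by $2^s$ bits, one may hope to describe the matrix by about $2^{s+t}$ bits. Each split halves the influence. Repeating gives $O(k)$ pieces of constant influence, and so suggests a description of $2^{O(k)}$ bits.

There are two obstacles. First, the pieces can only be described approximately, and $k$ constant errors cannot be added up. We therefore sum the error over all description lengths, and prove that this sum is nearly subadditive (Lemma~\ref{lem:merge}). Second, even a function of one unknown variable takes $\log n$ bits to describe, and we cannot pay this factor for each piece. We show that after a random translation, a short description makes real use of only a few variables, so that only these have to be named (Lemma~\ref{lem:rename}).

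Several ingredients are known. Random partitions of the coordinates are used in \cite{KKL20}. The first step of Lemma~\ref{lem:merge} is an entropy decrement argument as in \cite{Tao06,Mon08,RT12}. Lemma~\ref{lem:rename} uses Friedgut's argument \cite{Fri98} and the entropic proof \cite{IMR14} of Chang's lemma.

\subsection{Other related work}

Our covering theorem would follow from the Fourier entropy--influence conjecture \cite{FK96}, which to our knowledge is open (see \cite{PS26}). We do not prove that conjecture. The closest earlier result is that of Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKL20}, who showed that the spectrum of a function of influence $k$ is concentrated on $2^{O_\eps(k\log k)}$ coefficients. At $k=\sqrt n$ this does not improve on \cite{BT96}. Short descriptions are also known for narrow decision lists \cite{LWZ20} and for bounded low-degree polynomials \cite{EIS22}. Biau \cite{Bia26} studies the estimation of real-valued monotone functions of bounded influence.

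\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} states the two main theorems and derives their consequences. The theorems are proved in Sections~\ref{sec:lca} and~\ref{sec:cover}, which are independent of each other. The appendix contains two standard arguments.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation (posets and distances)}

Logarithms, entropy $H$ and mutual information $I$ are in base two. All constants hidden by $O(\cdot)$ are absolute. Domains are finite and carry the uniform distribution. We write $\dist(f,g)=\E|f-g|$ and $\|f\|^2=\E f^2$.

For a labeling $f$ of a poset $(P,\preceq)$, a pair $x\prec y$ is \emph{violated} if $f(x)>f(y)$. A \emph{sorting} of $f$ is a monotone labeling obtained from $f$ by a sequence of steps, each of which swaps the labels of a currently violated pair.

\subsection{Agnostic learning setting}

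The learner receives independent pairs $(x,y)\in\zo^n\times\zo$, where $x$ is uniform and $y$ has an arbitrary conditional distribution. The error of a hypothesis $g$ is $\Pr[g(x)\ne y]$, and $\opt$ is the least error of a monotone Boolean function.

\subsection{The LCA model}

We use the model of \cite{RTVX11,ARVX12}, with the same input access as \cite{LRV22}. One query returns the label of an element, or its immediate predecessors and successors. Elements have names of $O(\log N)$ bits. The LCA is given an element $x$ and a random seed, and outputs one label. It keeps no state between calls. It \emph{succeeds} on a seed if its outputs for all $x$ together form a sorting of the input.

\subsection{Boolean hypercube}

We write $g=\sum_{S\subseteq[n]}\hat g(S)\chi_S$, where $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. Let $x^{\oplus i}$ be $x$ with coordinate $i$ flipped. For $g:\zo^n\to[0,1]$, define
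\[
\Inf_i(g)=\E|g(x)-g(x^{\oplus i})|,\qquad
\Inf(g)=\sum_i\Inf_i(g),\qquad
M(g)=\sum_S\binom{|S|}{4}\hat g(S)^2 .
\]

\begin{fact}[see \cite{OD14}]\label{fact:cube}
Let $f:\zo^n\to\zo$ and $g:\zo^n\to\mathbb R$.
\begin{enumerate}
\item $\Inf(f)=4\sum_S|S|\hat f(S)^2$. If $f$ is monotone, then $\Inf(f)\le\sqrt n$.
\item (Hypercontractivity.) $\sum_S3^{-|S|}\hat g(S)^2\le(\E|g|^{4/3})^{3/2}$.
\item (Friedgut \cite{Fri98}.) If $k\ge1$ and $\Inf(f)\le k$, then $f$ is within distance $\eps$ of a Boolean function of $2^{O(k/\eps)}$ coordinates.
\end{enumerate}
\end{fact}

\section{Main results and consequences}\label{sec:main}

\begin{theorem}[Local sorting]\label{thm:lca}
Let $P$ be a poset with $N\ge2$ elements, each having at most $\Delta\ge2$ predecessors and at most $\Delta$ successors, and let $0<\delta\le1/2$. There is an LCA that, for every $f:P\to\zo$, gives access to a sorting of $f$ with probability at least $1-\delta$. It makes $\Delta^{O(1)}\log(N/\delta)$ queries per call. Its run-time and seed length are $\poly(\Delta,\log(N/\delta))$.
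\end{theorem}

\begin{remark}
Polynomial dependence on $\Delta$ is necessary. Place one element with label $1$ below $\Delta$ incomparable elements. In any sorting its label is the AND of the other $\Delta$ input labels, and computing this takes $\Omega(\Delta)$ queries.
\end{remark}

\begin{theorem}[Covering]\label{thm:cover}
Let $k\ge1$ and $0<\eps\le1/2$. Let $\mathcal P$ be a family of Boolean functions on $\zo^n$, each of total influence at most $k$, whose pairwise distances are at least $\eps$. Then
\[
\log|\mathcal P|\le2^{O(k/\eps)}\log(n+1).
\]
\end{theorem}

Our first consequence concerns real-valued labels. The corrector of \cite{LV23} for this setting makes $(\Delta\log N)^{O(\log h\log(1/\eps))}$ queries.

\begin{corollary}[Local correction]\label{cor:real}
In the setting of Theorem~\ref{thm:lca}, let $f:P\to[0,1]$ and $0<\eps<1$. There is an LCA making $\Delta^{O(1)}\eps^{-1}\log(N/(\eps\delta))$ queries that, with probability at least $1-\delta$, gives access to a monotone $g$ such that
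\[
\dist(g,f^*)\le\dist(f,f^*)+\eps\qquad\text{for every monotone }f^*:P\to[0,1].
\]
In particular, $\dist(f,g)$ is at most $\eps$ plus twice the distance of $f$ to monotonicity.
\end{corollary}

\begin{proof}
Let $m=\lceil2/\eps\rceil$. For $j\in[m]$ put $f_j=\mathbf 1[f\ge j/m]$ and $f_j^*=\mathbf 1[f^*\ge j/m]$. Sort each $f_j$ into $g_j$ with failure probability $\delta/m$, and let $g$ be the average of the $g_j$. As observed in \cite{LRV22}, swapping a violated pair never increases the distance to a monotone Boolean function. Hence $\dist(g_j,f_j^*)\le\dist(f_j,f_j^*)$. Pointwise, the average of $|f_j-f_j^*|$ is at most $|f-f^*|+1/m$, and the average of the $f_j^*$ is within $1/m$ of $f^*$. Both claims now follow from the triangle inequality.
\end{proof}

The covering theorem gives a learner in the usual way \cite{BI91}.

\begin{theorem}[Proper agnostic learning]\label{thm:learn}
There is an algorithm that, with probability at least $1-\delta$, outputs a monotone function of error at most $\opt+\eps$, using
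\[
O\!\left(\eps^{-2}\left(2^{O(\min\{\sqrt n/\eps,\;n\})}+\log(1/\delta)\right)\right)
\]
examples.
\end{theorem}

\begin{proof}
By exhaustive search, find a maximal family $\mathcal N$ of monotone functions with pairwise distances at least $\eps/2$. By maximality, some member has error at most $\opt+\eps/2$. Theorem~\ref{thm:cover} with $k=\sqrt n$ gives $\log|\mathcal N|\le2^{O(\sqrt n/\eps)}$, and trivially $\log|\mathcal N|\le2^n$. By Hoeffding's inequality, $O(\eps^{-2}\log(2|\mathcal N|/\delta))$ examples estimate the errors of all members to within $\eps/4$, with probability at least $1-\delta$. Output a member with the least estimate.
\end{proof}

Black \cite{Bla24} proved that there is a constant $c>0$ such that, for all $\eps\le c$, both learning monotone functions and testing monotonicity require $2^{\Omega(\min\{\sqrt n/\eps,n\})}$ uniform examples. For learning, see also \cite{BCO15}.

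\begin{corollary}[Tight bounds for learning and testing]\label{cor:test}
For $2^{-n}\le\eps\le c/3$ and success probability $2/3$, each of the following tasks has sample complexity $2^{\Theta(\min\{\sqrt n/\eps,\,n\})}$:
\begin{enumerate}
\item learning monotone functions to error $\eps$, whether or not the learner must be proper or agnostic;
\item distinguishing monotone functions from functions that are $\eps$-far from monotone;
\item estimating the distance to monotonicity to within additive error $\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the proof of Theorem~\ref{thm:learn}, the least estimate is within $3\eps/4$ of $\opt$, which solves the third task. An estimator with error $\eps/3$ is a tester for distance $\eps$. The upper bounds therefore follow from that proof, and the lower bounds follow from Black's theorem.
\end{proof}

\section{The LCA for poset sorting}\label{sec:lca}

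We prove Theorem~\ref{thm:lca} by describing a global random process, analyzing it, and then simulating it locally. We may assume that $\Delta$ is a power of two and that $\Delta\le2N$.

\subsection{A global view}

Place on each element $x$ a \emph{particle} with name $x$ and label $f(x)$. Particles keep their names and labels when they move, and $\pos(v)$ is the current position of particle $v$. A $1$-particle $v$ and a $0$-particle $w$ form a \emph{live edge} if $\pos(v)\prec\pos(w)$. To \emph{fire} a live edge is to exchange the positions of its endpoints. Let $B$ be the graph of initially live edges. Its degrees are at most $\Delta$.

\begin{lemma}[Effect of firing]\label{lem:fire}
Firing a matching of live edges creates no new live edge. Moreover, the live edges at any particle can be listed as $e_1,\dots,e_r$ so that firing any matching that contains $e_i$ kills all of $e_1,\dots,e_i$.
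\end{lemma}

\begin{proof}
Write $\pos'$ for the new positions. The $1$-particles only move up and the $0$-particles only move down. So if $vw$ is live afterwards, then $\pos(v)\preceq\pos'(v)\prec\pos'(w)\preceq\pos(w)$, and it was live before.

For a $1$-particle $v$, list its live neighbors $w_1,\dots,w_r$ so that $\pos(w_i)\prec\pos(w_j)$ implies $i<j$. If $vw_i$ fires and $vw_j$ survives, then $\pos(w_i)=\pos'(v)\prec\pos'(w_j)\preceq\pos(w_j)$, so $j>i$. The case of a $0$-particle is symmetric.
\end{proof}

Fix $\alpha=2^{-12}$ and $\kappa=2^{-21}$. The number of rounds $T=O(\log\Delta)$ is chosen below.

\medskip
\noindent\textbf{Algorithm 1 (global view).} Give each edge $e$ of $B$ the weight $p_0(e)=1/\Delta$. In round $t=0,\dots,T-1$, do the following.
\begin{enumerate}
\item Each edge $e$ of $B$ draws $\rho_t(e)$ uniformly from $(0,1]$. For each particle $v$ and each $0\le j\le t$, let
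\[
A_{t,j}(v)=\{e\ni v:\ \rho_t(e)\le2^{t-j}p_j(e)\}.
\]
\item Call $v$ \emph{crowded} if $|A_{t,j}(v)|>4^{t-j}$ for some $j$. Call it \emph{blocked} if $|A_{t,j}(v)|>4^{t-j}+1$ for some $j$.
\item Each unblocked $v$ with $A_{t,t}(v)\ne\emptyset$ selects a uniformly random member of this set, which has at most two members. Every edge selected by both of its endpoints fires.
\item If $e$ is no longer live, set $p_{t+1}(e)=0$. Otherwise set $p_{t+1}(e)=(1+\kappa)p_t(e)/2$ if at least one endpoint of $e$ is crowded, and $p_{t+1}(e)=(1+\kappa)p_t(e)$ if not.
\end{enumerate}
After the last round, process each connected component of live edges by firing its lexicographically first live edge until none is left.
\medskip

Dead edges have weight zero, so the edges fired in a round form a matching of live edges. By Lemma~\ref{lem:fire}, the final phase terminates and different components do not affect each other. Thus Algorithm~1 always outputs a sorting.

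\subsection{Analysis of Algorithm 1}

We show that the components left after $T$ rounds are small. Define
\[
d_t(v)=\sum_{e\ni v}p_t(e),\qquad
\lambda(d)=\min\{d,d^2\},\qquad
L_t(v)=\sum_{j=0}^t2^{j-t}\lambda(d_j(v)).
\]
We write $\Pr_t$ and $\E_t$ for probability and expectation conditioned on all rounds before round $t$.

\begin{lemma}[One round]\label{lem:round}
For every particle $v$,
\[
\Pr\nolimits_t[v\text{ is crowded in round }t]\le L_t(v),\qquad
\E_t\,d_{t+1}(v)\le(1+\kappa)d_t(v)-\frac{\lambda(d_t(v))}{32}.
\]
\end{lemma}

\begin{proof}
The variable $Y=|A_{t,j}(v)|$ is a sum of independent indicators, with mean at most $2^{t-j}d_j(v)$. Markov's inequality, applied to $Y$ and to $Y(Y-1)$, gives
\[
\Pr\nolimits_t[Y\ge4^{t-j}+1]\le\min\{2^{j-t}d_j(v),\ 4^{j-t}d_j(v)^2\}\le2^{j-t}\lambda(d_j(v)).
\]
Summing over $j$ proves the first claim.

For the second claim, write $d=d_t(v)$ and $X=d-d_{t+1}(v)/(1+\kappa)\ge0$. It suffices to show that $\E_tX\ge\lambda(d)/32$. List the live edges at $v$ as $e_1,\dots,e_r$ as in Lemma~\ref{lem:fire}. Let $s_i$ be the probability that neither endpoint of $e_i$ would be crowded if $e_i$ were removed from all the sets $A_{t,j}$. This event is independent of $\rho_t(e_i)$. Put $\sigma_i=s_ip_t(e_i)$ and $\sigma=\sum_i\sigma_i$.

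When the event fails, an endpoint of $e_i$ is crowded, and $e_i$ contributes at least $p_t(e_i)/2$ to $X$. Hence $\E_tX\ge(d-\sigma)/2$, which suffices if $\sigma\le d/2$.

When the event holds, neither endpoint is blocked. If also $\rho_t(e_i)\le p_t(e_i)$, then $e_i$ fires with probability at least $1/4$. Therefore
\[
\Pr\nolimits_t[e_i\text{ fires}]\ge\frac{s_i\min\{1,p_t(e_i)\}}{4}\ge\frac{\sigma_i}{4\max\{1,d\}}.
\]
At most one edge at $v$ fires, and firing $e_i$ kills $e_1,\dots,e_i$. So
\[
\E_tX\ge\sum_i\frac{\sigma_i}{4\max\{1,d\}}\sum_{j\le i}\sigma_j\ge\frac{\sigma^2}{8\max\{1,d\}}.
\]
If $\sigma>d/2$, this is at least $\lambda(d)/32$.
\end{proof}

For an edge $e$ of $B$, define
\[
Z_t(e)=1+\sum_{v\in e}\Bigl(d_t(v)+\frac{L_t(v)}{64}\Bigr),\qquad
\Psi_t(e)=\begin{cases}p_t(e)^{-\alpha}Z_t(e)&\text{if }p_t(e)>0,\\0&\text{otherwise.}\end{cases}
\]
Then $\Psi_0(e)\le4\Delta$. Since $Z_t(e)\ge1+p_t(e)$, we have $\Psi_t(e)\ge1$ as long as $e$ is live.

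\begin{lemma}[Potential]\label{lem:potential}
There is an absolute constant $\theta<1$ such that $\E_t\Psi_{t+1}(e)\le\theta\,\Psi_t(e)$.
\end{lemma}

\begin{proof}
Assume that $e$ is live, and put $\Lambda=\sum_{v\in e}L_t(v)$. For each endpoint, $d_{t+1}\le(1+\kappa)d_t$, and so $L_{t+1}\le L_t/2+2\lambda(d_t)$. Together with Lemma~\ref{lem:round}, this gives
\[
\E_t\Bigl[d_{t+1}+\frac{L_{t+1}}{64}\Bigr]\le d_t+\frac{L_t}{64}+\kappa d_t-\frac{L_t}{128}.
\]
We have $\kappa d\le64\kappa^2+\lambda(d)/256$ for all $d\ge0$: use the AM--GM inequality if $d\le1$, and $\kappa\le1/256$ otherwise. Since $\lambda(d_t)\le L_t$, it follows that
\begin{equation}\label{eq:Z}
\E_tZ_{t+1}\le Z_t+128\kappa^2-\Lambda/256.
\end{equation}

Let $C$ be the indicator that an endpoint of $e$ is crowded. Lemma~\ref{lem:round} gives $\E_tC\le\min\{1,\Lambda\}$. We always have $Z_{t+1}\le3Z_t$. Also $Z_t\le3+2\Lambda$, because $d\le1+\lambda(d)$. Hence $\E_t[CZ_{t+1}]\le15\Lambda$.

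As $2^\alpha\le1+\alpha$, the update rule gives
\[
\Psi_{t+1}\le((1+\kappa)p_t(e))^{-\alpha}(1+\alpha C)Z_{t+1}.
\]
Take expectations, and use \eqref{eq:Z}, $15\alpha\le1/256$ and $Z_t\ge1$. This proves the lemma with
\[
\theta=(1+\kappa)^{-\alpha}(1+128\kappa^2)\le\exp(-\alpha\kappa/2+128\kappa^2)<1.\qedhere
\]
\end{proof}

Put $R=(2\Delta)^8$ and $m=\lceil\log(N\Delta/\delta)\rceil$. Let $T$ be the least integer with $4\Delta\theta^T\le1/(8R)$.

\begin{lemma}[Shattering]\label{lem:shatter}
With probability at least $1-\delta$, every component of live edges after $T$ rounds has at most $mR$ edges.
\end{lemma}

\begin{proof}
Measure distances between edges in the line graph of $B$. At most $R$ edges lie within distance $7$ of a given edge. Call a set of $m$ edges a \emph{witness} if its members are at pairwise distance at least $7$, and joining the pairs at distance exactly $7$ makes it connected. Encoding a spanning tree by a traversal shows that there are at most $N\Delta(4R)^m$ witnesses.

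A component with more than $mR$ edges contains a witness. Indeed, start from any of its edges. While fewer than $m$ edges have been chosen, some edge of the component is at distance at least $7$ from all of them. By connectivity, one such edge is at distance exactly $7$ from the chosen set, and we add it.

Given the earlier rounds, $\Psi_{t+1}(e)$ is determined by the new positions and the crowding of the endpoints of $e$ and of their neighbors. These depend only on the draws $\rho_t$ of edges within distance $3$ of $e$, and on the selection coins of particles all of whose edges lie within that distance. So for the edges $e$ of a witness, the variables $\Psi_{t+1}(e)$ are conditionally independent. Applying Lemma~\ref{lem:potential} to their product in each round, we find that the whole witness survives with probability at most $(4\Delta\theta^T)^m\le(8R)^{-m}$. A union bound gives failure probability at most $N\Delta2^{-m}\le\delta$.
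\end{proof}

\subsection{Local implementation}

The predecessors and successors of an element can be listed by graph search in time $\poly(\Delta,\log N)$, using $O(\Delta)$ queries. This lets us compare two positions and list the neighbors of a particle in $B$.

Let $\textsc{State}(v,t)$ return the positions of $v$ at the start of rounds $0,\dots,t$, together with the rounds before $t$ in which $v$ was crowded. The states of the two endpoints of $e$ at time $t$ determine $p_t(e)$. The call $\textsc{State}(v,0)$ is trivial.

\medskip
\noindent\textbf{Algorithm 2 (computing $\textsc{State}(v,t+1)$).} To \emph{scan} a particle $x$, first compute $A_{t,0}(x)$ directly. Then, for $j=0,\dots,t$:
\begin{itemize}
\item If $|A_{t,j}(x)|>4^{t-j}+1$, stop and report that $x$ is blocked and crowded.
\item Otherwise, if $j<t$, call $\textsc{State}(\cdot,j+1)$ on both endpoints of every edge in $A_{t,j}(x)$, and use the answers to compute $A_{t,j+1}(x)$.
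\end{itemize}
Now call $\textsc{State}(v,t)$ and scan $v$. If $v$ selects an edge $vw$, also call $\textsc{State}(w,t)$ and scan $w$, to find out whether the edge fires and where $v$ moves.
\medskip

Since $p_{j+1}\le2p_j$, we have $A_{t,j+1}(x)\subseteq A_{t,j}(x)$. So a scan correctly determines whether $x$ is crowded and which edge it selects.

\begin{proof}[Proof of Theorem~\ref{thm:lca}]
Let $Q_t$ be the largest total number of calls made in computing a state at time $t$. Then $Q_0=1$ and
\[
Q_{t+1}\le1+2Q_t+4\sum_{j=0}^{t-1}(4^{t-j}+1)Q_{j+1}\le3Q_t+20\sum_{i=1}^t4^{t-i}Q_i .
\]
Since $3+20\cdot\frac87<32$, induction gives $Q_t\le32^t$. Thus a state at time $T$ costs $\Delta^{O(1)}$ queries, for every outcome of the randomness.

To find the final position of a particle, explore its component of live edges at time $T$ and run the final phase on that component. Abort if the component has more than $mR$ edges. A particle moves in only one direction, so the particle that ends at $x$ started at $x$ or at an element comparable to $x$. We compute the final positions of these at most $2\Delta+1$ particles, and return the label of the one at $x$. The total number of queries is $m\Delta^{O(1)}$, and the run-time is $\poly(\Delta,\log(N/\delta))$. By Lemma~\ref{lem:shatter}, with probability at least $1-\delta$ no call aborts, and all answers agree with Algorithm~1. The seed length is reduced in Appendix~\ref{app:seed}.
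\end{proof}

\section{The covering theorem}\label{sec:cover}

\subsection{Description length of a random function}

In this section a \emph{random function} $G$ takes values in $[0,1]$ and has a finitely supported distribution.

\begin{definition}
For an integer $u\ge0$, let
\[
q_u(G)=\min_{\mathcal C}\ \E\min_{\Gamma\in\mathcal C}\|G-\Gamma\|^2,
\]
where the \emph{codebook} $\mathcal C$ ranges over all sets of at most $2^{2^u}$ real functions. Let $\Phi(G)=\sum_{u\ge0}q_u(G)$.
\end{definition}

Thus $q_u(G)$ is the least mean squared error with which $G$ can be reconstructed from a message of $2^u$ bits. The message may be computed using randomness. The sequence $q_u(G)$ is nonincreasing, at most $1$, and eventually zero.

For a random function on $\zo^n$, where $n=0$ is allowed, $\Inf(G)$ and $M(G)$ denote expected values. We put
\[
K(G)=3+\Inf(G)+M(G),\qquad \ell(n)=\lceil\log\log(n+4)\rceil .
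\]
Theorem~\ref{thm:cover} will follow from the next statement.

\begin{theorem}\label{thm:phi}
Every random function $G$ on $\zo^n$ satisfies
\[
\Phi(G)\le\ell(n)+O\bigl(1+\Inf(G)+M(G)^{1/4}\bigr).
\]
\end{theorem}

We begin with a weaker bound. It uses the following form of Friedgut's argument, which is proved in Appendix~\ref{app:friedgut}.

\begin{lemma}\label{lem:friedgut}
Let $D\ge3$ be an integer, and let $J=J(G)$ consist of the $\min\{n,2^{7D}\}$ most influential coordinates of the realization of $G$. Then
\[
\E\sum_{S:\ |S|>D\text{ or }S\not\subseteq J}\hat G(S)^2=O(K(G)/D^4).
\]
\end{lemma}

\begin{lemma}[Crude bound]\label{lem:crude}
For $u\ge1$ we have $q_{u+\ell(n)}(G)=O(K(G)/u^2)$. Consequently $\Phi(G)\le\ell(n)+O(K(G))$.
\end{lemma}

\begin{proof}
Let $D=\lfloor\sqrt{u/12}\rfloor$. The claim is trivial if $D<3$. Otherwise, send the set $J$ of Lemma~\ref{lem:friedgut}. Also send the at most $2^{8D^2}$ coefficients $\hat G(S)$ with $S\subseteq J$ and $|S|\le D$, each rounded to a multiple of $2^{-5D^2}$. This takes at most $2^{12D^2}\log(n+4)\le2^{u+\ell(n)}$ bits. The error is at most $2^{-2D^2}+O(K(G)/D^4)$.
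\end{proof}

\subsection{Rows and columns}

For random variables with finite range, write $\mmse(X\mid Z)=\E(X-\E[X\mid Z])^2$. The next lemma says that if $A$ and $B$ are nearly independent, then knowing $B$ cannot make $A$ much less useful.

\begin{lemma}\label{lem:orth}
If $X$ takes values in $[0,1]$, then
\[
\mmse(X\mid Z)-\mmse(X\mid A,Z)\le\mmse(X\mid B,Z)-\mmse(X\mid A,B,Z)+3\sqrt{I(A;B\mid Z)}.
\]
\end{lemma}

\begin{proof}
Let $\xi_A=\E[X\mid A,Z]-\E[X\mid Z]$, and define $\xi_B$ and $\xi_{AB}$ likewise. Then $\E\xi_A^2=\mmse(X\mid Z)-\mmse(X\mid A,Z)$, and similarly for the other two. Also $\E\xi_{AB}\xi_A=\E\xi_A^2$ and $\E\xi_{AB}\xi_B=\E\xi_B^2$. Expanding $\E(\xi_{AB}-\xi_A-\xi_B)^2\ge0$ gives
\[
\E\xi_A^2\le\E\xi_{AB}^2-\E\xi_B^2+2\,\E\xi_A\xi_B .
\]
Given $Z$, the product $\xi_A\xi_B$ has mean zero under the product of the conditional laws of $A$ and $B$. Since $|\xi_A\xi_B|\le1$, Pinsker's and Jensen's inequalities give $\E\xi_A\xi_B\le\sqrt{2I(A;B\mid Z)}$.
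\end{proof}

\begin{lemma}[Subadditivity]\label{lem:merge}
Let $G$ be a random function on a product of two finite sets. Let $(a,b)$ be a uniform point of the product, independent of $G$, and consider the random functions $G_1=G(a,\cdot)$ and $G_2=G(\cdot,b)$. For every integer $U\ge2$,
\[
\sum_{u<U}q_u(G)\le\Phi(G_1)+\Phi(G_2)+O(\log U).
\]
\end{lemma}

\begin{proof}
For each $i$, fix a codebook attaining $q_i(G_1)$. Let $R_t$ list, for all $i<t$, the index of a codeword nearest to $G_1$ in the $i$th codebook. Then $R_t$ is a function of $(G,a)$ with fewer than $2^t$ bits. It determines $R_{t-1}$, and $R_0$ is empty. Define $C_s=C_s(G,b)$ from $G_2$ in the same way.

\emph{Step 1: making rows and columns nearly independent.} We construct messages $W_0,\dots,W_U$ that are functions of $G$ alone. The message $W_0$ is empty, and $W_u$ extends $W_{u-1}$. It has at most $2U^52^u$ bits, and satisfies
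\begin{equation}\label{eq:indep}
I(R_t;C_s\mid a,b,W_u)\le U^{-4}\qquad\text{whenever }s+t=u.
\end{equation}

At stage $u$, start from $W=W_{u-1}$. Suppose that \eqref{eq:indep} fails for $W$ and some pair $(s,t)$, where necessarily $s,t\ge1$. Since $b$ is independent of $(G,a)$, some fixed $b_0$ satisfies $I(R_t;C_s(G,b_0)\mid a,W)>U^{-4}$. Append $C_s(G,b_0)$ to $W$. This costs at most $2^s$ bits, and lowers $H(R_t\mid a,W)$ by more than $U^{-4}$. That entropy lies in $[0,2^t]$ and never increases as $W$ grows. So the pair $(s,t)$ is used at most $U^42^t$ times, for a total of at most $U^42^u$ bits. There are fewer than $U$ pairs, so the stage ends after adding at most $U^52^u$ bits. This gives the claimed length.

\emph{Step 2: telescoping.} Define
\[
V(s,t,u)=\mmse\bigl(G(a,b)\mid a,b,C_s,R_t,W_u\bigr),\qquad
\Sigma_u=\sum_{s+t=u}V(s,t,u).
\]
The function $V$ is nonincreasing in each argument. Let $1\le t\le u\le U$. Apply Lemma~\ref{lem:orth} with $A=R_t$, $B=C_{u-t}$ and $Z=(a,b,R_{t-1},W_u)$. Since $R_t$ determines $R_{t-1}$, the chain rule and \eqref{eq:indep} give $I(A;B\mid Z)\le U^{-4}$. Therefore
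\[
V(0,t-1,u)-V(0,t,u)\le V(u-t,t-1,u)-V(u-t,t,u)+3U^{-2}.
\]
On the right, bound $V(u-t,t-1,u)$ by $V(u-t,t-1,u-1)$. Summing over $t=1,\dots,u$ gives
\[
V(0,0,u)-V(0,u,u)\le\Sigma_{u-1}-\bigl(\Sigma_u-V(u,0,u)\bigr)+3/U.
\]
The codeword named last in $R_u$ can be used to predict $G(a,b)$, so $V(0,u,u)\le q_{u-1}(G_1)$. Likewise $V(u,0,u)\le q_{u-1}(G_2)$. Now sum over $u$. Since $\Sigma_0\le1$ and $\Sigma_U\ge0$,
\[
\sum_{u=1}^UV(0,0,u)\le\Phi(G_1)+\Phi(G_2)+4.
\]

\emph{Step 3: decoding.} From $W_u$ we reconstruct $G$ as $\E[G\mid W_u]$, with error $V(0,0,u)$. Hence $q_{u+\gamma}(G)\le V(0,0,u)$, where $\gamma=\lceil\log(2U^5)\rceil$. The terms $q_0(G),\dots,q_\gamma(G)$ contribute at most $\gamma+1$, and the lemma follows.
\end{proof}

\subsection{Reducing the number of variables}

\begin{lemma}[Renaming]\label{lem:rename}
Let $G$ be a random function on $\zo^n$, and let $U=\lceil K(G)\rceil$. There is a random function $G'$ on $n'\le2^{7U}$ variables such that $\Inf(G')\le\Inf(G)$, $M(G')\le M(G)$, and
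\[
\Phi(G)\le\sum_{u<U}q_u(G')+\ell(n)+O(\log U).
\]
\end{lemma}

\begin{proof}
Let $J$ be the set from Lemma~\ref{lem:friedgut} with $D=U$, and let $n'=|J|$. Average $G$ over the coordinates outside $J$, and renumber the coordinates of $J$ as $1,\dots,n'$. Call the result $G_0$. Let $z\in\zo^{n'}$ be uniform and independent of $G$, and put $G'(x)=G_0(x\oplus z)$. None of these operations increases $\Inf$ or $M$. We will show that, for an integer $\gamma$ with $\ell(n)\le\gamma\le\ell(n)+O(\log U)$,
\begin{equation}\label{eq:rename}
q_{u+\gamma}(G)\le q_u(G')+O(1/U)\qquad\text{for all }u\ge0.
\end{equation}
The lemma follows from this. Indeed, the first $\gamma$ terms of $\Phi(G)$ sum to at most $\gamma$, the next $U$ terms are bounded by \eqref{eq:rename}, and by Lemma~\ref{lem:crude} the rest sum to $O(K(G)/U)=O(1)$.

Fix a codebook attaining $q_u(G')$. Let $w$ be the index of a codeword $\Gamma_w$ nearest to $G'$. Define
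\[
\beta_S=\E[\chi_S(z)\mid G,w],\qquad
L=\bigcup\{S\subseteq[n']:\ |S|\le U,\ |\beta_S|\ge1/U\}.
\]
The set $L$ is a function of $(G,w)$.

\emph{The set $L$ is usually small.} Condition on values of $G$ and $w$. From the sets in the union, greedily choose $S_1,\dots,S_r$ that cover $L$, each containing an element that lies in no earlier one. Then $|L|\le Ur$, and the $S_i$ are linearly independent over $\mathbb F_2$. A random sign with mean $\beta$ has entropy at most $1-\beta^2/2$. Extend the $S_i$ to a basis. By subadditivity, the conditional entropy of $z$ is at most $n'-r/(2U^2)$. On the other hand, $H(z\mid G,w)\ge n'-2^u$. Thus $\E|L|\le2U^32^u$, and $|L|\le2U^42^u$ except with probability at most $1/U$.

\emph{The coordinates outside $L$ can be discarded.} Let $\Gamma^L=\sum_{S\subseteq L}\hat\Gamma_w(S)\chi_S$. Since $\hat G'(S)=\hat G_0(S)\chi_S(z)$, comparing with the conditional variance gives
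\[
\E\bigl[(\hat G'(S)-\hat\Gamma_w(S))^2\mid G,w\bigr]\ge(1-\beta_S^2)\hat G_0(S)^2 .
\]
So replacing $\hat\Gamma_w(S)$ by zero raises the conditional expected error by at most $\beta_S^2\hat G_0(S)^2$. If $S\not\subseteq L$, then $|S|>U$ or $|\beta_S|<1/U$. Hence
\[
\E\|G'-\Gamma^L\|^2\le q_u(G')+U^{-2}+\E\sum_{|S|>U}\hat G_0(S)^2 .
\]

\emph{The message.} If $|L|>2U^42^u$, send a symbol that is decoded as the zero function. This adds at most $1/U$ to the expected error. Otherwise send $w$ and, for each $i\in L$, the number $i$, the bit $z_i$, and the original name of that coordinate in $[n]$. The length is $O(U^42^u\log(n+4))$, which is at most $2^{u+\gamma}$ for a suitable $\gamma$.

The function $\Gamma^L$ depends only on the coordinates in $L$, so the decoder can undo the translation and the renumbering. By Parseval's identity, its error as an approximation to $G$ is $\|G'-\Gamma^L\|^2+\sum_{S\not\subseteq J}\hat G(S)^2$. By Lemma~\ref{lem:friedgut}, the total expected error is at most $q_u(G')+1/U+U^{-2}+O(K(G)/U^4)$. This proves \eqref{eq:rename}.
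\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:phi}]
For a random function $G$ on $n$ variables, write $\Phi^*(G)=\Phi(G)-\ell(n)$. Take $G'$ and $U$ from Lemma~\ref{lem:rename}. Partition the variables of $G'$ into two sets $A$ and $B$, and let $G_1$ and $G_2$ be the random row and column from Lemma~\ref{lem:merge}. For every partition, $\Inf(G_1)+\Inf(G_2)=\Inf(G')$. Parseval's identity gives
\[
M(G_1)+M(G_2)=\E\sum_S\left[\binom{|S\cap A|}4+\binom{|S\cap B|}4\right]\hat G'(S)^2 .
\]
For a uniformly random partition, this has mean $M(G')/8$. Fix a partition for which it is at most $M(G')/8$. Both $G_1$ and $G_2$ have at most $2^{7U}$ variables, and $\ell(2^{7U})=O(\log U)$. So Lemmas~\ref{lem:rename} and~\ref{lem:merge} give
\begin{gather*}
\Phi^*(G)\le\Phi^*(G_1)+\Phi^*(G_2)+O(\log K(G)),\\
\Inf(G_1)+\Inf(G_2)\le\Inf(G),\qquad M(G_1)+M(G_2)\le M(G)/8 .
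\end{gather*}

Let $2^r$ be the least power of two that is at least $\max\{1,\Inf(G),M(G)^{1/4}\}$. Apply this step recursively to depth $r$. At depth $j$ there are $2^j$ random functions, and their average value of $K$ is at most
\[
3+2^{r-j}+16^{r-j}\le5\cdot16^{r-j}.
\]
By concavity of the logarithm, the losses at depth $j$ sum to $O(2^j(1+r-j))$. Their sum over all $j<r$ is $O(2^r)$. By Lemma~\ref{lem:crude}, the values of $\Phi^*$ at depth $r$ also sum to at most $O(2^r)$. Hence $\Phi^*(G)\le O(2^r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We first prove the bound
\begin{equation}\label{eq:weak}
\log|\mathcal P|\le2^{O(k/\eps)}\bigl(\log(n/\eps+4)\bigr)^{O(1)}.
\end{equation}
Let $r$ be the least odd integer with $r\ge1/\eps$. For $f\in\mathcal P$, define $F_f=f(x^1)\oplus\dots\oplus f(x^r)$ on $rn$ variables. Its influence is at most $rk$. If $\dist(f,g)=\eta\ge\eps$, then
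\[
\|F_f-F_g\|^2=\frac{1-(1-2\eta)^r}2\ge\frac{1-e^{-2}}2>\frac14 .
\]

Put $\tau=1/(16rk)$ and $G_f=\sum_Se^{-\tau|S|}\hat F_f(S)\chi_S$. This is the noise operator applied to $F_f$, so it is an average of translates of $F_f$. Hence $G_f$ takes values in $[0,1]$, and $\Inf(G_f)\le rk$. Also
\[
M(G_f)\le\max_{s\ge0}s^4e^{-2\tau s}=O((rk)^4).
\]
Since $(1-e^{-y})^2\le y$ for $y\ge0$, Fact~\ref{fact:cube} gives $\|F_f-G_f\|^2\le\tau rk/4=1/64$. Thus $\|G_f-G_g\|>1/4$ for distinct $f,g\in\mathcal P$.

Let $G=G_f$ for a uniformly random $f\in\mathcal P$. Theorem~\ref{thm:phi} gives $\Phi(G)\le\ell(rn)+O(rk)$. For $u=\lceil128\,\Phi(G)\rceil$, we have $q_u(G)\le\Phi(G)/(u+1)\le1/128$. By Markov's inequality, at least half of the functions $G_f$ are within norm $1/8$ of a codeword in an optimal codebook. No two of them can share such a codeword. Therefore $|\mathcal P|\le2\cdot2^{2^u}$, which proves \eqref{eq:weak}.

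It remains to improve the dependence on $n$. By Friedgut's theorem, each $f\in\mathcal P$ is within distance $\eps/100$ of a function of at most $m=2^{O(k/\eps)}$ coordinates. Fix the other inputs of $f$ at random. The resulting function has expected distance at most $\eps/50$ from $f$, and expected influence at most $k$. By Markov's inequality, some choice gives distance at most $\eps/4$ and influence at most $3k$. The functions obtained in this way have pairwise distances at least $\eps/2$. Group them by their sets of unfixed coordinates. There are at most $(n+1)^m$ groups. By \eqref{eq:weak}, applied in dimension at most $m$, the logarithm of the size of each group is at most $2^{O(k/\eps)}$.
\end{proof}

\appendix
\section{Standard proofs}

\subsection{Seed length in Theorem~\ref{thm:lca}}\label{app:seed}

We use bounded independence, as in \cite{ARVX12}. Every threshold $2^{t-j}p_j(e)$ is an integer multiple of $2^{-b}$, for a common $b=O(\log\Delta)$. So we may draw $\rho_t(e)$ uniformly from the multiples of $2^{-b}$ in $(0,1]$ without changing the distribution of the process. The randomness then consists of words of $b$ bits, each indexed by a round and by one or two particles.

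The proof of Lemma~\ref{lem:shatter} is a union bound over the events that a fixed witness survives. Algorithm~2 decides each such event by adaptively reading at most $k=m\Delta^{O(1)}$ words. Each possible sequence of reads has the same probability under $k$-wise independent words as under fully independent ones, so the union bound still holds. Such words can be generated by a random polynomial of degree less than $k$ over a binary field of size $N^{O(1)}$. This takes a seed of $O(k\log N)$ bits, and time $\poly(k,\log N)$ per word.

\subsection{Proof of Lemma~\ref{lem:friedgut}}\label{app:friedgut}

Fix a realization $g$ of $G$. The function
\[
\tfrac12\bigl(g(x)-g(x^{\oplus i})\bigr)=\sum_{S\ni i}\hat g(S)\chi_S(x)
\]
is bounded by $1$ in absolute value, and its $L^1$ norm is at most $\Inf_i(g)$. By hypercontractivity,
\[
\sum_{S\ni i,\ |S|\le D}\hat g(S)^2\le3^D\Inf_i(g)^{3/2}.
\]
Every $i\notin J$ has $\Inf_i(g)\le2^{-7D}\Inf(g)$. Summing over these $i$ gives
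\[
y:=\sum_{S\not\subseteq J,\ |S|\le D}\hat g(S)^2\le3^D2^{-7D/2}\Inf(g)^{3/2}\le\bigl(2^{-D}\Inf(g)\bigr)^{3/2}.
\]
Since $y\le1$, we have $y\le y^{2/3}\le2^{-D}\Inf(g)$. The sets with $|S|>D$ contribute at most $M(g)/\binom{D+1}4$. Adding the two bounds and taking expectations proves the lemma. \qed

\end{document}
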